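\documentclass{amsart}
\usepackage{amssymb,euscript,hyperref}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bK}{\mathbb K}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bZ}{\mathbb Z}
\newcommand{\scrD}{\EuScript D}\newcommand{\scrE}{\EuScript E}\newcommand{\scrF}{\EuScript F}
\newcommand{\scrG}{\EuScript G}\newcommand{\scrO}{\EuScript O}\newcommand{\scrS}{\EuScript S}
\newcommand{\HH}{\mathit{HH}}\newcommand{\HF}{\mathit{HF}}
\newcommand{\OC}{\mathit{OC}}\newcommand{\CO}{\mathit{CO}}
\newcommand{\QSt}{\mathit{QSt}}\newcommand{\eps}{\epsilon}

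\title{Elliptic curves and monotone Fukaya categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the derived category of a complex elliptic curve is a summand of the Fukaya category of some closed monotone symplectic manifold if and only if the curve is defined over a number field. The starting point is a Weierstrass cubic over $\bZ[1/6]$, attached to any two odd-dimensional Lagrangian spheres that meet in one point. We prove that quantum Steenrod operations count the points of this cubic modulo $p$. We also prove Seidel's conjecture on the Fukaya category of the bidegree $(1,2)$ threefold, where the curve turns out to be $X_1(15)$.
\end{abstract}

\maketitle

\section{Introduction}

The Fukaya category of a closed monotone symplectic manifold needs no Novikov parameter, and it is built from integer counts. An algebraic variety which shows up in such a category should therefore be an arithmetic object. This paper determines which elliptic curves show up, and explains how their arithmetic is recorded by genus zero Gromov-Witten theory with mod $p$ coefficients.

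\subsection{Background}
Seidel \cite{seidel-formal} associated a formal group to every closed monotone symplectic manifold $X$. It is meant to describe the automorphisms of the Fukaya category near the identity. The leading term of its $p$-th power map is a component of the quantum Steenrod operation $\QSt_p$, namely
\[
Q\Xi_p: H^{\mathrm{odd}}(X;\bF_p) \longrightarrow H^{\mathrm{odd}}(X;\bF_p).
\]
For $p = 2h+1$, this is $1/h!$ times the $t^h$-coefficient of $\QSt_p$, where $t$ is the equivariant parameter of degree $2$. For a hypersurface of bidegree $(1,2)$ in $\bC P^1 \times \bC P^3$, Seidel found that $Q\Xi_p$ is multiplication by the $p$-th coefficient of the weight two newform of level $15$. He conjectured \cite[Conjecture 9.12]{seidel-formal} that the Fukaya category has a summand equivalent to the derived category of a genus one curve, whose Jacobian lies in the corresponding isogeny class.

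Behind that conjecture are two general questions. Why should Steenrod operations count points on a curve? And which curves can one get? The second question is quite different from its counterpart for the two-torus \cite{polishchuk-zaslow}, where the mirror moves with a complexified K\"ahler parameter. In the monotone case there is no such parameter to adjust, and to our knowledge no elliptic curve was previously known to appear.

\subsection{Which curves appear}
For a ring $R$ and $\lambda \in R$, let $\scrF(X;R)_\lambda$ be the $\bZ/2$-graded monotone Fukaya category \cite{sheridan16}. Its objects are monotone Lagrangian branes, with rank one local systems, whose disc potential is $\lambda$. We write $D^\pi$ for the split-closed triangulated envelope. Given an elliptic curve $E$ over a field, let $\scrD(E)$ be the result of reducing the grading of the dg category $\mathit{Perf}(E)$ mod $2$, and then applying $D^\pi$.

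\begin{theorem} \label{th:belyi}
For an elliptic curve $E$ over $\bC$, the following are equivalent:
\begin{itemize}
\item[(i)] $E$ can be defined over a number field.
\item[(ii)] $\scrD(E)$ is a direct summand of $D^\pi\scrF(X;\bC)_\lambda$, for some closed monotone symplectic manifold $X$ and some $\lambda$.
\item[(iii)] The same holds with $X$ a smooth Fano hypersurface in a toric variety.
\end{itemize}
\end{theorem}

The statement has the shape of Belyi's theorem: a class of geometric objects without moduli produces exactly the curves over $\bar\bQ$. There is no $B$-field or bulk deformation in it. The price is that $X$, and its dimension, depend on $E$.

\subsection{Lagrangian spheres and point counts}
Suppose that $\dim X = 2n$, with $n \geq 3$ odd. A {\em pair of spheres} will mean two Lagrangian spheres $A,B \subset X$ which intersect transversally in exactly one point. The open-closed map gives a class $\OC(1_B) \in H^{\mathrm{odd}}(X;\bF_p)$, which is the Poincar\'e dual of $B$ plus terms of lower degree. Set
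\[
\ell_B(x) = \int_X x \cdot \OC(1_B).
\]
This functional is nonzero, because $A \cdot B = \pm 1$.

\begin{theorem} \label{th:main}
A pair of spheres determines a Weierstrass cubic $E$ over $\bZ[1/6]$, possibly singular, with the following properties.
\begin{itemize}
\item[(i)] For every prime $p \geq 5$,
\[
\ell_B \circ Q\Xi_p = (1 - \# E(\bF_p))\, \ell_B.
\]
\item[(ii)] If $E$ is smooth over a field $\bK$ of characteristic $\neq 2,3$, then $A$ and $B$ split-generate a direct summand of $D^\pi\scrF(X;\bK)_\lambda$ which is equivalent to $\scrD(E_\bK)$.
\end{itemize}
\end{theorem}

We make no assumption on generation of the Fukaya category. By the modularity theorem \cite{bcdt}, we get:

\begin{corollary} \label{th:modular}
For almost all $p$, the eigenvalue in Theorem \ref{th:main}(i) is: the $p$-th coefficient of a weight two newform, if $E_\bQ$ is smooth; a Legendre symbol $(\frac{d}{p})$, for a fixed integer $d \neq 0$, if $E_\bQ$ is nodal; and zero if $E_\bQ$ is cuspidal. If the eigenvalue differs from $0,\pm 1$ for a single $p \geq 5$, then $E_\bQ$ is smooth.
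\end{corollary}

\begin{example}
For the cubic and quartic threefolds $Q\Xi_p = 0$, and for the intersection of two quadrics in $\bC P^5$ it is $(\frac{-1}{p})$ times the identity \cite[Section 9]{seidel-formal}. A smooth curve cannot behave like that, since its trace of Frobenius is $\equiv 2$ mod $5$ for infinitely many $p$. So any pair of spheres gives a cuspidal cubic in the first two cases. In the third case it gives a nodal cubic, whose branches are conjugate over $\bQ(\sqrt{-1})$.
\end{example}

\subsection{Seidel's conjecture}
In the original example, we can identify the curve itself, and not only its isogeny class.

\begin{theorem} \label{th:seidel}
Let $Y_3 \subset \bC P^1 \times \bC P^3$ be a smooth hypersurface of bidegree $(1,2)$. It contains a pair of spheres, and the associated cubic is the curve $X_1(15)$ of conductor $15$,
\begin{equation} \label{eq:x15}
E: \; y^2 + xy + y = x^3 + x^2.
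\end{equation}
Hence, $\scrD(E_\bK)$ is a summand of the Fukaya category over any field $\bK$ of characteristic $\neq 2,3,5$. In characteristic zero, it is all of $D^\pi\scrF(Y_3;\bK)_{-1}$. Over $\bC$, the remaining nonzero parts have $\lambda = 0$, $8$, $-4 \pm 4\sqrt{-1}$, and each of them is generated by an object whose endomorphisms form a nondegenerate Clifford algebra.
\end{theorem}

The curve \eqref{eq:x15} has exactly four rational points \cite{cremona}. This has a consequence in symplectic topology.

\begin{corollary} \label{th:four}
The maximal number of pairwise disjoint, homologically nontrivial Lagrangian spheres in $Y_3$ is four.
\end{corollary}

The closest geometric precedent is due to Smith \cite{smith}. For $g \geq 2$ and over $\bC$, he relates the analogous hypersurface in $\bC P^1 \times \bC P^{2g+1}$ to the Fukaya category of a genus $g$ surface. Kim \cite{kim} has recently studied an infinitesimal grading, and the resulting Calabi-Yau dimension, for the summand in Theorem \ref{th:seidel}.

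\subsection{Structure of the paper}
Section \ref{sec:algebra} extends the classification of $A_\infty$-structures by Weierstrass cubics, due to Lekili and Perutz \cite{lekili-perutz}, to the $\bZ/2$-graded case. Section \ref{sec:hasse} combines it with Chen's categorical description of quantum Steenrod operations \cite{chen}. That gives Theorem \ref{th:main}, up to a constant which depends only on $p$. Section \ref{sec:examples} treats $Y_3$, which also fixes the constant, and then a fivefold whose cubic moves in moduli when one turns on a $B$-field. Section \ref{sec:realize} shows that suitable algebraic $B$-fields can be traded for extra dimensions, and deduces Theorem \ref{th:belyi}. Of Seidel's formal group we use only the operation $Q\Xi_p$, and we do not attempt to identify the group itself.

\section{Weierstrass cubics\label{sec:algebra}}

This section is purely algebraic. We consider a small graded algebra, and show that every $\bZ/2$-graded $A_\infty$-structure on it has a $\bZ$-graded leading term. That leading term is a cubic curve.

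\subsection{The graded theory}
Let $R$ be a field, or a normal noetherian domain of characteristic zero, with $6 \in R^\times$. Let $\scrS$ be the graded $R$-linear category with two objects $A,B$, and the following basis of morphisms: the identities; $\alpha: A \to B$ of degree $0$; $\beta: B \to A$ of degree $1$; and $\eps_A = \beta\alpha$, $\eps_B = \alpha\beta$. All longer words in $\alpha,\beta$ vanish.

A Weierstrass cubic is a projective curve $E = \{y^2 = P(x)\}$, where $P \in R[x]$ is monic of degree $3$, together with the section $\infty$ and the differential $dx/2y$. The sheaves $A = \scrO$ and $B = \scrO_\infty$ split-generate $\mathit{Perf}(E)$, and their Ext algebra is $\scrS$. Here, $\eps_B$ is the tangent vector at $\infty$ dual to the differential.

\begin{theorem}[\cite{lekili-perutz}] \label{th:lp}
Every minimal $\bZ$-graded $A_\infty$-structure on $\scrS$ arises in this way from a Weierstrass cubic over $R$, which is unique up to isomorphism.
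\end{theorem}

We also need one part of the computation of $\HH^*(\scrS)$ in \cite{lekili-perutz}. Over $\bC$,
\begin{equation} \label{eq:hh1}
\text{a Hochschild cocycle of length $d \geq 2$ and degree $1-d$ is a coboundary.}
\end{equation}
Indeed, $\HH^1(\scrS)$ is $H^1(\scrO) \oplus H^0(\mathit{Der}\,\scrO)$ for the cuspidal cubic. It has dimension three, and is accounted for by $\eps_A$, $\eps_B$ and the Euler derivation, which have length $\leq 1$.

In characteristic $p = 2h+1 \geq 5$, the Hasse invariant $H_p(E)$ is the coefficient of $x^{p-1}$ in $P^h$. We recall its classical properties, which also hold for singular $E$. Frobenius takes the generator of $H^1(E,\scrO)$ dual to the differential to $H_p(E)$ times itself. Rescaling the differential multiplies $H_p$ by a $(p-1)$-st power. Over $\bF_p$, one has $H_p(E) = 1 - \# E(\bF_p)$. Finally, a singular cubic over a field has the form $y^2 = x^3 + dx^2$, and then
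\begin{equation} \label{eq:singular}
H_p(E) = d^h.
\end{equation}

\subsection{Mod two gradings}
An {\em $A_2$-pair} in a $\bZ/2$-graded $A_\infty$-category consists of two objects, together with an identification of their cohomological morphisms with $\scrS$. Take a strictly unital minimal model $\mu$. Using the $\bZ$-grading of $\scrS$, write
\[
\mu = \sum_{j \text{ even}} \mu_j, \qquad \text{where $\mu^d_j$ has degree $2-d+j$.}
\]

\begin{lemma} \label{th:low}
Let $d \geq 2$. A Hochschild cochain of $\scrS$ of length $d$ and degree $<-d$ is zero. A Hochschild cocycle of length $d$ and degree $-d$ is zero.
\end{lemma}

\begin{proof}
The first part holds because $\scrS$ lives in degrees $0$ and $1$. A cochain $\phi$ of degree $-d$ takes inputs of degree $1$ to an output of degree $0$. Since there is no morphism $B \to A$ of degree $0$, it can be nonzero only on $(\eps_A,\dots,\eps_A)$ and $(\eps_B,\dots,\eps_B)$. Evaluate the cocycle equation on $(\alpha,\beta,\eps_B,\dots,\eps_B)$. The only surviving term is $\pm\phi(\eps_B,\dots,\eps_B)$. The same works for $A$.
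\end{proof}

\begin{proposition} \label{th:leading}
We have $\mu_j = 0$ for $j<0$. Hence, $\mu_0$ is a $\bZ$-graded $A_\infty$-structure. Its cubic $E(A,B)$ is independent of the minimal model, and compatible with base change. If $R$ is a field and $E = E(A,B)$ is smooth, then $D^\pi(\scrS,\mu) \simeq \scrD(E)$.
\end{proposition}

\begin{proof}
By Lemma \ref{th:low}, the only possible negative index is $j = -2$. Take the smallest $d$ with $\mu^d_{-2} \neq 0$. The part of the $A_\infty$-equation with $d+1$ inputs and total index $-2$ says that $\mu^d_{-2}$ is a cocycle, which contradicts the Lemma. An isomorphism between two minimal models has components of degrees $1-d+j$, with $j$ even. Again those with $j<0$ vanish, so the $j = 0$ part is an isomorphism of the leading terms. Compatibility with base change follows from uniqueness in Theorem \ref{th:lp}.

Now let $E$ be smooth, and take the smallest $j>0$ with $\mu_j \neq 0$. Then $\mu_j$ is a cocycle for $\mu_0$, and its class lies in $\HH^{2+j}(\scrS,\mu_0) = \HH^{2+j}(E) = 0$. A bounding cochain has components of length $d$ and degree $1+j-d$, and these vanish for $d<j$. The associated gauge transformation removes $\mu_j$ without changing the terms of lower index. Since $d \geq j$, the infinite composition of these transformations converges. It takes $\mu$ to $\mu_0$.
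\end{proof}

The next statement will let us follow a cubic along a functor which is not fully faithful.

\begin{lemma} \label{th:rigid}
Take two $A_2$-pairs over $\bC$, with minimal models $\mu$ and $\mu'$. Let $M \neq 0$ be a finite-dimensional $\bZ/2$-graded algebra. Suppose that there is an $A_\infty$-functor $\Phi: (\scrS,\mu) \to M \otimes (\scrS,\mu')$ with $\Phi^1(z) = 1 \otimes z$. Then the two cubics are isomorphic.
\end{lemma}

\begin{proof}
Write $\Phi = \sum_{j \in \bZ} \Phi_j$, where $\Phi^d_j$ has degree $1-d+j$ for the grading of $\scrS$. By Lemma \ref{th:low}, we have $j \geq -1$. The first nonzero $\Phi^d_{-1}$ would be a Hochschild cocycle with values in a sum of copies of $\scrS$, so there is none. Hence, $\Phi_0$ is a functor between the leading terms, with coefficients in $M^{\mathrm{even}}$. We may therefore assume that everything is $\bZ$-graded, with $M$ in degree zero.

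Choose a vector space splitting $M = \bC 1 \oplus M'$. Suppose inductively that $\Phi^i = 0$ for $2 \leq i < d$, and that $\mu^i = \mu'^i$ for $i \leq d$. With $\delta$ the Hochschild differential, the next functor equation is
\[
\delta \Phi^d = \pm 1 \otimes (\mu^{d+1} - \mu'^{d+1}).
\]
A gauge transformation of $\mu$ removes the $\bC 1$-component of $\Phi^d$. After that, both sides of the equation must vanish. By \eqref{eq:hh1}, $\Phi^d$ is then a coboundary, and a homotopy of functors removes it. This completes the induction, and shows that $\mu$ and $\mu'$ are gauge equivalent.
\end{proof}

\subsection{The category $\scrD(E)$}
Let $E$ be an elliptic curve in characteristic zero. Then $\scrD(E)$ is smooth and proper, with $\dim \HH_* = 4$ and $\dim \HH^{\mathrm{even}} = 2$. Since coherent sheaves on $E$ have homological dimension one, every object has the form $\scrG_0 \oplus \scrG_1[1]$, for coherent sheaves $\scrG_0,\scrG_1$ (see \cite{keller05}).

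Over an algebraically closed field, Atiyah's classification \cite{atiyah} says that a simple sheaf has coprime rank and degree, and is determined by its rank and determinant. Moreover, Fourier-Mukai equivalences act transitively on simple sheaves.

\begin{lemma} \label{th:torelli}
Over $\bC$, the category $\scrD(E)$ is indecomposable, and it determines $E$.
\end{lemma}

\begin{proof}
It is generated by two indecomposable objects with a nonzero morphism between them, which proves the first part. Now take any $A_2$-pair in it. Both objects are shifts of simple sheaves, so after an autoequivalence $B = \scrO_\infty$. Then $A$ is a line bundle, and after tensoring with its inverse $A = \scrO$. Hence, $E$ is the cubic of any $A_2$-pair in $\scrD(E)$.
\end{proof}

\section{Hasse invariants\label{sec:hasse}}

We now apply this to Lagrangian spheres. The main point is that the equivariant $p$-th power of $\eps_B$ computes the action of Frobenius on $H^1(E,\scrO)$. Open-closed maps then turn that into a statement about $Q\Xi_p$.

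\subsection{Floer-theoretic setup}
We use the following properties of $\scrF(X)_\lambda$ from \cite[Section 2]{sheridan16}. It satisfies Poincar\'e duality, in the form of a weak proper Calabi-Yau structure. The open-closed map $\OC$ is a map of modules over quantum cohomology, which acts through the closed-open map $\CO$. Over $\bC$, the image of $\OC$ lies in the generalized eigenspace $\mathit{QH}_\lambda$ of quantum multiplication by $c_1$, and the category is zero if that eigenspace is.

Over a field, a smooth split-closed triangulated subcategory of $D^\pi\scrF(X)_\lambda$ is admissible, since the ambient category is proper. By duality, its left and right orthogonals agree. So it is a direct summand. Ganatra \cite{ganatra} shows that $\OC$ is injective on the Hochschild homology of such a subcategory. He also shows that the subcategory is everything if its $\HH^{\mathrm{even}}$ has dimension at least $\dim \mathit{QH}^{\mathrm{even}}_\lambda$.

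As an auxiliary device, we will sometimes twist by a homomorphism $H_2(X) \to R^\times$ (a $B$-field), for simply connected $X$. One represents it by a cocycle, and equips each brane with a trivialization of that cocycle. Each pseudo-holomorphic curve then acquires a weight, which depends only on its relative homotopy class and is multiplicative under gluing. The Floer-theoretic identities we quote come from cobordisms of moduli spaces within fixed relative homotopy classes, so they remain valid with these weights. In particular, $Q\Xi_p$ becomes the weighted sum of its components.

\begin{lemma} \label{th:pair}
A pair of spheres, suitably oriented, is an $A_2$-pair in $\scrF(X;R)_\lambda$ for some $\lambda$. This holds with or without twisting.
\end{lemma}

\begin{proof}
The complex $\mathit{CF}(A,B)$ has rank one, so its differential vanishes. The square of that differential is the difference of the disc potentials, which therefore agree. Take $\mathit{CF}(B,B)$ to be generated by the unit and the point class. The differential of the point class is a multiple of the unit. That multiple acts by zero on $\HF(A,B) = R$, hence vanishes. The same applies to $A$.

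Choose orientations so that $\HF(A,B)$ is even. Since $n$ is odd, $\HF(B,A)$ is odd. By Poincar\'e duality, the two products of their generators are invertible multiples of the point classes. Longer products vanish for parity reasons.
\end{proof}

We normalize the identification with $\scrS$ so that $\eps_B$ is the point class, with $\int_X \OC(\eps_B) = 1$. Taking $R = \bZ[1/6]$ defines the cubic in Theorem \ref{th:main}. Part (ii) of that theorem follows from Proposition \ref{th:leading} and the remarks above.

\subsection{Equivariant powers}
Fix $p = 2h+1 \geq 5$, and work over a field of characteristic $p$. We recall some constructions from \cite{chen}. The $p$-fold Hochschild complex of an $A_\infty$-category consists of cyclic words with $p$ distinguished entries. It computes Hochschild homology, and $\bZ/p$ acts on it by rotation. Its equivariant cohomology $\HH^{\bZ/p}_*$ is defined by adjoining variables $t$ and $\theta$, of degrees $2$ and $1$. Setting both to zero gives a map $\HH^{\bZ/p}_* \to \HH_*$.

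A closed endomorphism $z$ of an object defines a class $[z^{\otimes p}] \in \HH^{\bZ/p}_*$, represented by the word which has only distinguished entries. This depends only on the cohomology class of $z$, and is natural under $A_\infty$-functors. In what follows, $\bZ$-gradings on Hochschild homology are cohomological.

\begin{lemma} \label{th:frobenius}
There is a constant $\gamma'_p \in \bF_p$, depending only on $p$, with the following property. For every $A_2$-pair, with cubic $E$, one can write $[\eps_B^{\otimes p}] = t^h Z$ in $\HH^{\bZ/p}_*(\scrS,\mu)$, where the image of $Z$ in $\HH_*(\scrS,\mu)$ is $\gamma_p' H_p(E) [\eps_B]$.
\end{lemma}

\begin{proof}
We begin with a universal computation. Let $\Lambda = \bF_p[\eps]/\eps^2$, with $|\eps| = 1$, carrying an additional weight grading which counts the $\eps$'s. The Hochschild homology of $\Lambda$ lies in degrees $0$ and $1$. Therefore, the quotient of the equivariant complex by $t$ has cohomology in degrees $\leq 2$, and every equivariant class of degree $\geq 3$ is divisible by $t$. Fix a class $Z_\Lambda$, of degree $1$ and weight $p$, with $[\eps^{\otimes p}] = t^h Z_\Lambda$.

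The algebra $\Lambda$ is the derived endomorphism algebra of the origin in $\mathrm{Spec}\,\bF_p[s]$, compatibly with weights. By the localization sequence \cite{keller98}, its degree $1$ Hochschild homology is the local cohomology group
\[
H^1_{\{0\}}(\scrO) = \bF_p[s^{\pm 1}]/\bF_p[s].
\]
Here $s^{-i}$ spans the weight $i$ part. In particular, $[\eps]$ is a nonzero multiple of $s^{-1}$, and the image of $Z_\Lambda$ is a multiple of $s^{-p}$. We can therefore write that image as $\gamma'_p\, \mathit{Fr}([\eps])$, where $\mathit{Fr}$ is Frobenius.

Now choose an \'etale coordinate $s$ at $\infty \in E$, with $ds$ equal to the given differential at that point. This identifies the perfect complexes supported at $\infty$ with those supported at the origin of the line. It gives an $A_\infty$-functor from $\Lambda$ (with scalars extended) to $(\scrS,\mu_0)$, taking $\eps$ to $\eps_B$. On degree $1$ Hochschild homology, the functor induces the natural map $H^1_{\{\infty\}}(\scrO) \to H^1(E,\scrO)$. That map commutes with Frobenius. It sends $s^{-1}$ to the generator dual to the differential, up to sign. So the image $z$ of $Z_\Lambda$ satisfies
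\begin{equation} \label{eq:relation}
z = \gamma'_p H_p(E) [\eps_B] \quad \text{in } \HH_*(\scrS,\mu_0).
\end{equation}

It remains to pass from $\mu_0$ to $\mu$. They agree on the endomorphisms of $B$, by strict unitality and because $\mu_j(\eps_B,\dots,\eps_B)$ has degree $2+j$. Hence, the same functor maps $\Lambda$ to $(\scrS,\mu)$, and we let $Z$ be the image of $Z_\Lambda$. The relation \eqref{eq:relation} is given by the $\mu_0$-boundary of a Hochschild chain of degree $0$. Applying $\mu_j$ to that chain, for $j>0$, gives a chain of degree $1+j \geq 3$. But all Hochschild chains of $\scrS$ have degree $\leq 1$. So \eqref{eq:relation} also holds for $\mu$.
\end{proof}

\subsection{Quantum Steenrod operations}
Let $Q\Sigma_x$ be the quantum Steenrod endomorphism of $H^*(X)[[t,\theta]]$ associated to a class $x$ \cite{seidel-wilkins}. It satisfies $Q\Sigma_x(1) = \QSt_p(x)$. Chen constructs a $t$-linear map $\OC^{\bZ/p}: \HH_*^{\bZ/p}(\scrF(X)_\lambda) \to H^*(X)[[t,\theta]]$, which reduces to $\OC$ modulo $(t,\theta)$. By \cite[Theorem 1.2]{chen}, it intertwines $Q\Sigma_x$ with the equivariant cap product, in which $\CO(x)$ is applied at each distinguished entry. We need only the special case
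\begin{equation} \label{eq:chen}
Q\Sigma_x\big(\OC^{\bZ/p}[1_B^{\otimes p}]\big) = \pm \OC^{\bZ/p}[\CO^0(x)^{\otimes p}],
\end{equation}
where $\CO^0(x) \in \HF(B,B)$ is the length zero part. Since $x$ and $n$ will be odd, all Koszul signs $\pm$ in this subsection depend only on $p$.

\begin{proposition} \label{th:hasse}
There is a constant $\gamma_p \in \bF_p$, depending only on $p$, such that for every pair of spheres (with or without twisting) and every $x \in H^{\mathrm{odd}}(X;\bF_p)$,
\[
\ell_B(Q\Xi_p(x)) = \gamma_p\, H_p(E)\, \ell_B(x)^p.
\]
\end{proposition}

\begin{proof}
Set $\theta = 0$ throughout. The module property of $\OC$ gives $\CO^0(x) = \pm \ell_B(x) \eps_B$. By Lemma \ref{th:frobenius}, the integral over $X$ of the right hand side of \eqref{eq:chen} is
\[
\pm \gamma_p' H_p(E)\, \ell_B(x)^p\, t^h + O(t^{h+1}).
\]
The operation $Q\Sigma_x$ is defined using $\bC P^1$, with $x$ inserted at the $p$-th roots of unity, the input at $0$, and the output at $\infty$. The involution $z \mapsto 1/z$ exchanges input and output, and inverts the rotation. Hence, for $y \in H^{\mathrm{odd}}(X)$,
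\[
\int_X Q\Sigma_x(y) = \pm \int_X \QSt_p(x)|_{t \mapsto -t} \cdot y.
\]
For odd $x$, the operation $\QSt_p(x)$ has no terms of equivariant degree $<p-2$ \cite[Lemma 5.3 and Section 7]{seidel-formal}. So it equals $h!\, Q\Xi_p(x)\, t^h + O(t^{h+1})$. The integral of the left hand side of \eqref{eq:chen} is therefore $\pm h!\, \ell_B(Q\Xi_p(x))\, t^h + O(t^{h+1})$. Now compare coefficients.
\end{proof}

\section{Two Fano hypersurfaces\label{sec:examples}}

We compute the cubic, as a function of the $B$-field, for the threefold $Y_3$ and for a hypersurface $Y_5 \subset (\bC P^2)^3$ of tridegree $(1,1,1)$. The first computation also shows that $\gamma_p = 1$.

\subsection{Spheres from cusps}
The following standard construction is stated with a fibre $F$, for later use. For now, $F$ is a point.

\begin{lemma} \label{th:kahler}
Let $V' \to V$ be a holomorphic map of compact K\"ahler manifolds. Suppose that over a ball with coordinates $w$, it is a trivial bundle with toric fibre $F$. Take a K\"ahler class on $V'$, and a K\"ahler form $\omega_F$ in its restriction to $F$. Then the class contains a K\"ahler form which equals $\sqrt{-1}\partial\bar\partial |w|^2 + \omega_F$ over a smaller ball. That ball can be kept fixed under small changes of $w$.
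\end{lemma}

\begin{proof}
Over the ball, write a K\"ahler form in the given class as $\omega_F + \sqrt{-1}\partial\bar\partial\phi$. Let $\chi$ be a cutoff function on the ball, equal to $1$ near the centre. For small $\delta>0$, the potential $\phi + \delta\chi\log|w|^2$ still defines a positive form away from the central fibre. Replace it by its regularized maximum with $|w|^2 - C$, for large $C$. A small change of the second function does not affect the argument.
\end{proof}

Suppose that a linear system of Fano hypersurfaces in $V$ has a member with an $A_2$ singularity, and that their first Chern class is the restriction of a K\"ahler class on $V$. In suitable local coordinates, which vary continuously, the nearby smooth members are
\[
w_0^3 + \tau_1 w_0 + \tau_0 + w_1^2 + \cdots + w_n^2 = 0,
\]
with $\tau_0,\tau_1$ small. By Lemma \ref{th:kahler}, we may take the monotone form to be standard in these coordinates. The matching spheres over two paths joining the three roots \cite[Section 6]{khovanov-seidel} then form a pair, which lies as close to the singular point as we like.

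For $Y_3$, take the affine equation
\[
z_2^2 - z_1z_3 + s(z_3 - z_1^2) = z_2^2 - z_1^3 + (s-z_1)(z_3-z_1^2).
\]
For $Y_5$, use affine coordinates $x,y,z \in \bC^2$, and take
\[
x_1y_1z_1 + Q(x,y) + Q(y,z) + Q(z,x), \qquad Q(x,y) = x_1y_2 - x_2y_1 + x_2y_2.
\]
The kernel of the Hessian at the origin is the line $\{x_1 = y_1 = z_1,\; x_2 = y_2 = z_2 = 0\}$, and the cubic term is nonzero on it. So in both cases we have an $A_2$ singularity, and hence a pair of spheres.

\subsection{The threefold}
Let $R = \bZ[1/6][a^{\pm 1},b^{\pm 1}]$. Twist $Y_3$ so that curves of bidegree $(d_1,d_2)$ have weight $a^{d_1}b^{d_2}$. Let $\scrE$ be the cubic over $R$ associated to any pair of spheres.

\begin{proposition} \label{th:threefold}
Up to rescaling the differential by a unit of $\bZ[1/6]$, the cubic $\scrE$ is
\[
G_3: \; y^2 + axy + aby = x^3 + bx^2.
\]
Moreover, $\gamma_p = 1$ for all $p \geq 5$.
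\end{proposition}

\begin{proof}
{\em Step 1: smoothness.} We use the computation in \cite[Example 9.11]{seidel-formal}, keeping homology classes separate. This is allowed because the underlying covariant constancy holds class by class \cite[Theorem 1.4]{seidel-wilkins}. It says that $c_1$ acts on $H^{\mathrm{odd}} = H^3$ as $-a$, and that $Q\Xi_p$ is multiplication by
\begin{equation} \label{eq:h3}
\sum_{d_1+2d_2 = p-1} \frac{a^{d_1}b^{d_2}}{(d_1!)^2(d_2!)^4} = \sum_{m=0}^h \binom{2m}{m}^2 a^{p-1-2m}b^m.
\end{equation}
The equality uses $i!\,(p-1-i)! \equiv (-1)^{i+1}$. After completing the square and setting $\xi = x+b$, the curve $G_3$ becomes
\begin{equation} \label{eq:g3}
\eta^2 = \xi\big(4(\xi-b)^2 + a^2\xi\big).
\end{equation}
Expanding the $h$-th power of the right hand side, and using $(-4)^m\binom{h}{m} \equiv \binom{2m}{m}$, shows that \eqref{eq:h3} is $H_p(G_3)$. Proposition \ref{th:hasse}, with $x$ dual to $A$, now gives
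\begin{equation} \label{eq:compare}
H_p(G_3) = \gamma_p H_p(\scrE) \quad \text{in } R/p.
\end{equation}
The polynomial $H_5(G_3) = a^4 + 4a^2b + b^2$ is squarefree over $\bF_5$. In view of \eqref{eq:singular}, the discriminant of $\scrE$ is nonzero. So $\scrE$ is smooth over $\bK = \bQ(a,b)$.

{\em Step 2: a Lagrangian torus.} Degenerate $Y_3$ to $\{s_0z_0z_1 = s_1z_2z_3\}$. This is a toric Fano variety whose only singularities are four nodes, so it has a small resolution. By \cite[Theorem 1.2]{nnu}, $Y_3$ contains a monotone torus $L$ whose Maslov index two discs correspond to the toric divisors, each counting $+1$.

There are eight such divisors. Each is given by the vanishing of one of $s_0,z_0,z_1$ and one of $s_1,z_2,z_3$, the combination $(s_0,s_1)$ being excluded. Its disc meets those two coordinate hyperplanes once, and the others not at all, which determines the weights. The disc potential is
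\[
W = a(1+x_0+x_1)(1+x_2+x_3) - a \quad \text{on the torus } \{x_0x_1x_2x_3 = b/a^2\}.
\]
As Seidel observed in the untwisted case, its critical locus contains a genus one curve. This is the curve $C$ on which both factors vanish. Setting $x_0 = -v$ and $x_2 = -v'$, it is
\[
C: \; v(1-v)v'(1-v') = b/a^2.
\]
It is smooth, and along it $W = -a$ and the Hessian has rank two. Solving the quadratic equation for $v'$, and substituting $\xi = b(1-1/v)$, shows that $C$ is birational to \eqref{eq:g3} over $\bK$.

The other critical points have $x_0 = x_1 = x_2 = x_3 = x$, with $x^4 = b/a^2$. Their critical values are $4a(x+x^2)$. In the logarithmic directions $(1,-1,0,0)$, $(0,0,1,-1)$, $(1,1,-1,-1)$, the Hessian is diagonal with entries $2ax(1+2x)$, $2ax(1+2x)$, $4ax$. So these four points are nondegenerate.

{\em Step 3: generation.} Fix an embedding $\bK \subset \bC$. At any critical point, the Floer cohomology of $L$ is the Clifford algebra of the Hessian \cite[Section 4]{sheridan16}. The four isolated critical values are therefore eigenvalues of $c_1$. They are distinct, and different from $-a$. The spheres have $\lambda = -a$, since their classes lie in $H^3$. By injectivity of $\OC$ on the summand they generate, $\dim \mathit{QH}_{-a} \geq 4$.

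Since $\dim H^*(Y_3) = 8$, the generalized eigenspaces have dimensions exactly $4,1,1,1,1$, and the even part of the first one has dimension $2$. By Ganatra's criterion, the spheres split-generate the first part of the Fukaya category. Nondegenerate Clifford algebras are smooth, so they split-generate the other four. An object which vanishes after a field extension is zero. Hence, the spheres also split-generate over any field between $\bK$ and $\bC$.

{\em Step 4: identifying the curve.} Let $K = \bK(C)$. The generic point of $C$ makes $L$ into an object over $K$. By Step 3, it has the form $\scrG_0 \oplus \scrG_1[1]$, for sheaves on $\scrE_K$. The determinant of $\scrG_0$, twisted by a multiple of $\infty$, is a point $e \in \scrE(K)$.

A $\bK$-embedding $\sigma: K \to \bC$ gives a complex point of $C$, hence an object $L_\sigma$. Its endomorphism algebra is $\mathit{End}(\bC^{1|1}) \otimes \bC[\eps]/\eps^2$, with $\eps$ odd. It follows that $\sigma\scrG_0$ is a simple sheaf. Suppose that $\sigma(e) = \sigma'(e)$. Then $\sigma\scrG_0 \cong \sigma'\scrG_0$ by Atiyah's classification, and so $\HF(L_\sigma,L_{\sigma'}) \neq 0$. But a nontrivial rank one local system on a torus has no cohomology. Hence the two local systems agree, which means that $\sigma = \sigma'$.

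This shows that the coordinates of $e$ generate $K$ over $\bK$. In other words, $\scrE_\bK$ is birational to $C$, and hence isomorphic to $G_3$ over $\bK$.

{\em Step 5: the differential.} We now know that the standard invariants satisfy $c_4(\scrE) = r^4c_4(G_3)$ and $c_6(\scrE) = r^6c_6(G_3)$, for some $r \in \bK^\times$. Since $c_4(G_3) = a^4 - 16a^2b + 16b^2$ is squarefree in the factorial ring $R$, we have $r \in R$. Equation \eqref{eq:compare} says that $\gamma_p r^{p-1} = 1$ in $R/p$. So $r$ mod $p$ lies in $\bF_p^\times$, and $\gamma_p = 1$. As this holds for all $p \geq 5$, $r$ is a unit of $\bZ[1/6]$.
\end{proof}

Together with Proposition \ref{th:hasse}, this completes the proof of Theorem \ref{th:main}. Corollary \ref{th:modular} follows from that theorem, modularity, and \eqref{eq:singular}.

\begin{proof}[Proof of Theorem \ref{th:seidel}]
Set $a = b = 1$. Then $G_3$ becomes \eqref{eq:x15}, which has discriminant $-15$. The four isolated critical points remain nondegenerate, with values $8$, $0$, $-4 \pm 4\sqrt{-1}$. So Step 3 applies unchanged.
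\end{proof}

\begin{proof}[Proof of Corollary \ref{th:four}]
A homologically nontrivial sphere has nonzero image under $\OC$, lying in $H^3$. So it is a nonzero object of $D^\pi\scrF(Y_3;\bQ)_{-1} = \scrD(E_\bQ)$, whose even endomorphisms are scalars. Up to shift, it is a geometrically simple sheaf defined over $\bQ$. Disjoint spheres give orthogonal sheaves. These must have the same rank and degree, and different determinants. There are at most $\# E(\bQ) = 4$ of them.

Conversely, the degeneration from Step 2 has four disjoint vanishing cycles. They are not all nullhomologous, since $b_3(Y_3) = 2$ while the toric small resolution has $b_3 = 0$. Automorphisms of the nodal variety permute the nodes transitively, so none of the vanishing cycles is nullhomologous.
\end{proof}

\subsection{The fivefold}
Now let $R = \bZ[1/6][a^{\pm 1},b^{\pm 1},c^{\pm 1}]$. Twist $Y_5$ so that curves of tridegree $(i,j,k)$ have weight $a^ib^jc^k$, and let $\scrE$ be the cubic of any pair of spheres. Consider
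\begin{equation} \label{eq:g5}
G_5: \; y^2 + a_1xy + a_3y = x^3, \qquad a_1 = a+b+c, \;\; a_3 = abc.
\end{equation}
Where this curve is smooth, $(0,0)$ is a point of order three. Let $G_5'$ be the quotient by that point, with the induced differential. The quotient map is \'etale in characteristic $p \geq 5$, so $H_p(G_5') = H_p(G_5)$.

\begin{lemma} \label{th:h5}
$H_p(\scrE) = H_p(G_5)$ for all $p \geq 5$.
\end{lemma}

\begin{proof}
We have $c_1(Y_5) = 2\Omega$, where $\Omega$ is the sum of the three hyperplane classes. The cohomology is torsion-free, and $H^{\mathrm{odd}} = H^5$. For degree reasons, only classes with $i+j+k = p-1$ contribute to $Q\Xi_p$. These are in the range of \cite[Corollary 9.3]{seidel-formal}. That result expresses $\int y\, \QSt_p(x)$, in each class with $0 < i+j+k < p$, as
\[
t^{-2} \big\langle (1-t^{-1}\psi)^{-1}\, y\, \mathit{St}_p(x) \big\rangle_1
\]
plus terms which contain a two-point invariant $\langle y, \psi^d z\rangle_2$. Take $x,y \in H^5$. Both classical and quantum multiplication by $\Omega$ vanish on $H^5$, for degree reasons. By the divisor and topological recursion relations, those two-point invariants vanish as well.

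The classical operation is $\mathit{St}_p(x) = h!\, t^{5h} x$, plus terms of higher degree in $H^*(Y_5)$. By Givental's theorem \cite{givental}, the one-point descendant invariant of a point is $(i+j+k)!/(i!j!k!)^3$. So $Q\Xi_p$ is a scalar, and Proposition \ref{th:hasse} gives
\begin{equation} \label{eq:h5}
H_p(\scrE) = \sum_{i+j+k = p-1} \frac{(p-1)!}{(i!\,j!\,k!)^3}\, a^ib^jc^k.
\end{equation}

On the other hand, $H_p(G_5)$ is the coefficient of $(xyz)^{p-1}$ in the $(p-1)$-st power of the homogeneous equation. That is,
\[
H_p(G_5) = \sum_m \frac{(p-1)!}{(m!)^3(p-1-3m)!}(-a_3)^m a_1^{p-1-3m}.
\]
In terms of rising factorials, its $a^ib^jc^k$-coefficient is
\[
\frac{(p-1)!}{i!\,j!\,k!} \sum_m \frac{(-i)_m(-j)_m(-k)_m}{(m!)^3}.
\]
The Pfaff-Saalsch\"utz identity says that
\[
\sum_m \frac{(-i)_m(-j)_m(-k)_m}{(m!)^2\,(-i-j-k)_m} = \frac{(i+j)!\,(j+k)!\,(i+k)!}{i!\,j!\,k!\,(i+j+k)!}.
\]
For $i+j+k = p-1$ we have $(-i-j-k)_m \equiv m!$, and the right hand side is congruent to $(i!j!k!)^{-2}$. The outcome agrees with \eqref{eq:h5}.
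\end{proof}

\begin{proposition} \label{th:fivefold}
There is a $G \in \{G_5,G_5'\}$ with the following property. At every $(a,b,c) \in (\bC^*)^3$ where $G_5$ is smooth, the fibres of $\scrE$ and $G$ are isomorphic.
\end{proposition}

\begin{proof}
Since $H_5(G_5) = a_1(a_1^3 + a_3)$ is not a square, $\scrE$ is generically smooth. Let $S \subset \mathrm{Spec}\,R$ be the open subset where both $\scrE$ and $G_5$ are smooth. At an $\bF_p$-point of $S$, their traces of Frobenius agree mod $p$, by Lemma \ref{th:h5}. For $p \geq 17$, the Hasse bound forces them to be equal. Such points have density one. By Chebotarev's theorem \cite[Chapter 9]{serre}, the two rational Tate modules have the same character. By Faltings' theorem for finitely generated fields \cite[Chapter VI]{faltings}, there is an isogeny $G_5 \to \scrE$ over $\bQ(a,b,c)$. We may assume that its kernel is cyclic.

Over the $(a_1,a_3)$-plane, \eqref{eq:g5} is the universal curve with a differential and a point of order three. The map $(a,b,c) \mapsto (a_1,a_3)$ has irreducible general fibre. Hence, the geometric monodromy group of $G_5$ is $\Gamma_1(3)$. That group surjects onto $\mathit{SL}_2(\bF_l)$ for primes $l \neq 3$. It preserves exactly one subgroup of order $3$, and no cyclic subgroup of order $9$. So $\scrE$ is generically isomorphic to $G_5$ or $G_5'$.

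The differentials differ by some factor $r \in \bQ(a,b,c)^\times$. Equality of Hasse invariants gives $r^{p-1} \equiv 1$ mod $p$ for almost all $p$, so $r$ is constant. Therefore, the invariants $(c_4,c_6)$ of the two families agree up to a constant rescaling, at every complex point where $G_5$ is smooth.
\end{proof}

\section{Trading $B$-fields for dimensions\label{sec:realize}}

By Proposition \ref{th:fivefold}, every elliptic curve appears in some twisted Fukaya category of $Y_5$. To remove the twisting, we construct a Fano manifold which fibres over $Y_5$, with toric general fibre. The weights will then come from a local system on the monotone torus in that fibre.

Critical local systems only supply algebraic units, which is not enough. We therefore let the fibre break into two components over a divisor, which replaces a unit $\kappa$ by $1+\kappa$. That factor is familiar from wall-crossing \cite{aak}, and from the conjectures of Lekili and Segal \cite{lekili-segal} on singular symplectic quotients.

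\subsection{The fibre}
Let $F$ be a toric Fano manifold, and $T \subset F$ its monotone torus. A local system $\rho$ on $T$ is a homomorphism from the lattice of the fan to $\bC^*$. The disc potential is $W_F(\rho) = \sum_v \rho(v)$, where $v$ runs over the ray generators \cite{cho-oh}.

We use $\bC P^1$-bundles over products of copies of $\bC P^{N-1}$. Their ray generators are $\pm g$ and $e_{j,1},\dots,e_{j,N}$, for $j$ in a finite set containing $0$, with relations
\begin{equation} \label{eq:fibre}
e_{j,1} + \cdots + e_{j,N} = m_j g, \qquad 0 < m_j < N.
\end{equation}
We require that $N \geq 4$ and $m_0 = 1$, and write $e = e_{0,1}$.

\begin{lemma} \label{th:unit}
For every algebraic unit $\kappa$, there is such an $F$, and a nondegenerate critical point $\rho$ of $W_F$, with $\rho(e) = \kappa$.
\end{lemma}

\begin{proof}
Let $P$ be the minimal polynomial of $\kappa$, and $d$ its degree. The ring $\bZ[\kappa]$ contains $\kappa^{-1}$, and has the basis $\kappa,\dots,\kappa^d$. Choose an even $N > d+1$ with $\kappa^N \equiv 1$ mod $d!\,\bZ[\kappa]$. Then $\kappa^N - \kappa^{-N}$ is divisible by $d!$. Hence there are integers $n_m$ such that $\kappa$ is a root of
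\[
f(w) = w^N - w^{-N} + \sum_{m=1}^{d+1} m\, n_m w^m.
\]
After adding $(d+1)!\,wP(w)$ if necessary, it is a simple root.

For each $m$, take $|n_m|$ indices $j$ with $m_j = m$, and give them the sign $\varsigma_j$ of $n_m$. Add two more indices with $m_j = 1$ and opposite signs, and call the positive one $0$. Define
\[
\rho(g) = \kappa^N, \qquad \rho(e_{j,i}) = \varsigma_j \kappa^{m_j}.
\]
This respects \eqref{eq:fibre}, because $N$ is even.

In logarithmic coordinates, the tangent space is a sum of subspaces which are orthogonal for the Hessian. For each $j$, one can vary the $\log\rho(e_{j,i})$ by amounts $\delta_i$ which add up to zero. There, the first derivative vanishes, and the Hessian $\varsigma_j\kappa^{m_j}\sum_i \delta_i^2$ is nondegenerate. The remaining direction consists of varying $\log\kappa$. There, the first two derivatives are $Nf(\kappa) = 0$ and $N\kappa f'(\kappa) \neq 0$.
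\end{proof}

\subsection{The total space}
Let $f_1,f_2,f_3$ be the ray generators for $\bC P^2$, and set $f_4 = f_3 + e$. Consider two toric varieties which map to $\bC P^2$, with general fibre $F$:
\begin{itemize}
\item[(I)] The $F$-bundle whose additional rays are $f_1,f_2,f_4$.
\item[(II)] The blowup of $\bC P^2 \times F$ along the stratum given by $\{f_3,e\}$. Its additional rays are $f_1,f_2,f_3,f_4$.
\end{itemize}

\begin{lemma} \label{th:ample}
In both cases, $c_1$ minus the pullback of the hyperplane class is ample.
\end{lemma}

\begin{proof}
The cone of curves is generated by the primitive relations \cite{batyrev}. The hyperplane class evaluates on a relation as the coefficient of $f_1$. The relations, and the degrees of our class on them, are:
\[
\begin{array}{ll|ll}
g + (-g) = 0 & 2 & f_1+f_2+f_3 = 0 & 2 \\
e_{j,1} + \cdots + e_{j,N} = m_jg \;\; & N-m_j \;\; & f_3 + e = f_4 & 1 \\
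f_1+f_2+f_4 = e & 1 & f_4 + e_{0,2} + \cdots + e_{0,N} = f_3 + g \;\; & N-2
\end{array}
\]
The left column is the list for (I). Both columns together form the list for (II), by the rule for blowups \cite{sato}. All degrees are positive.
\end{proof}

Fix algebraic units $\kappa_1 \neq -1$, $\kappa_2$, $\kappa_3$, and apply Lemma \ref{th:unit} to each. Use construction (II) for the first and (I) for the other two, and take the product. The result is a toric morphism
\[
\pi: V' \longrightarrow V = (\bC P^2)^3.
\]
From now on, $F$ denotes its general fibre, $T$ the monotone torus, and $\rho$ the product local system. After multiplying with $\bC P^1$ (and one of its critical local systems) if necessary, we assume that $\nu = \dim T$ is even. Let $D_1,D_2,D_3 \subset V$ be the divisors given by $f_3$ in the three factors.

Place the $A_2$ singularity from Section \ref{sec:examples} in the open orbit of $V$. Let $Y = Y_5$ be a nearby smooth hypersurface, transverse to $D_1$. Set
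\[
X = \pi^{-1}(Y).
\]
This is the blowup of an $F$-bundle over $Y$ along a smooth centre. It is Fano, by adjunction and Lemma \ref{th:ample}. Apply Lemma \ref{th:kahler} to both $V$ and $V'$. We get monotone K\"ahler forms on $Y$ and $X$, and an open subset $U \subset Y$ containing a pair of spheres $A,B$, such that $\pi^{-1}(U) = U \times F$ as a K\"ahler manifold. Here $U$ lies in a ball inside the open orbit, and the trivialization comes from the given splitting of lattices. One can arrange this for finitely many $V'$ at once, with the same $(Y,A,B)$.

\begin{proposition} \label{th:transfer}
The untwisted category $D^\pi\scrF(X;\bC)_\lambda$, for $\lambda = W_F(\rho)$, contains an $A_2$-pair whose cubic is the fibre of $\scrE$ at
\begin{equation} \label{eq:weights}
(a,b,c) = (1+\kappa_1,\kappa_2,\kappa_3).
\end{equation}
\end{proposition}

The next two subsections prove this. We use the Lagrangians $\tilde A = A \times T$ and $\tilde B = B \times T$, with the local system $\rho$ and the Spin structure given by the invariant framing of $T$. They are monotone, since their relative second homology is generated by $H_2(X)$ and discs in the fibre.

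\subsection{Lifting polygons}
Choose Floer data and perturbation data for $A,B \subset Y$ which, outside a compact subset of $U$, consist of the given complex structure and zero Hamiltonian terms. Every polygon has its boundary in $U$, so this leaves enough freedom for transversality. For the same reason, generic data make all spaces of polygons with prescribed orders of contact with $D_1$ regular (see \cite[Section 6]{cieliebak-mohnke}). For the endomorphisms of each sphere, we use small data, based on a Morse function with two critical points.

Lift these data to $X$, by taking the product with $F$ over $U$. Any solution $\tilde u$ of the lifted equation projects to a solution $u$ in $Y$. Let $\Delta \subset X$ be the sum of the divisors given by the rays of $F$. The toric boundary of $V$ has reduced preimage, so $c_1(X) = \pi^*c_1(Y) + \Delta$. Correspondingly, the moduli space containing $\tilde u$ has expected dimension
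\begin{equation} \label{eq:excess}
\nu + \iota(\tilde u), \qquad \iota(\tilde u) = \dim(u) + 2\,\tilde u \cdot \Delta.
\end{equation}
Here, $\dim(u)$ is the dimension of the moduli space containing $u$, taken to be $-1$ for a stationary strip. The intersection number is nonnegative.

The same formula applies to Maslov indices and Chern numbers. Nonconstant discs in $Y$ have Maslov index $\geq 4$. Hence, the Maslov index two discs on $\tilde A$ and $\tilde B$ are the standard ones in the fibres, and both objects have potential $W_F(\rho)$. Similarly, no sphere of Chern number one meets $U \times T$.

\begin{lemma} \label{th:regular}
Every solution $\tilde u$ is regular.
\end{lemma}

\begin{proof}
The map $\pi$ is a submersion, except along a locus where it is modelled on $(z_1,z_2) \mapsto z_1z_2$, with the target coordinate defining $D_1$. Suppose that $\tilde u$ meets this locus with vanishing orders $r_1,r_2 \geq 1$. Then $u$ has contact order $r = r_1+r_2$ with $D_1$ at that point. There is an exact sequence of bundles with Cauchy-Riemann operators and real boundary conditions,
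\[
0 \longrightarrow K \longrightarrow \tilde u^*TX \longrightarrow I \longrightarrow 0.
\]
Here, $I \subset u^*TY$ is the subsheaf of sections whose normal component vanishes to order $\min(r_1,r_2)$ at each such point.

The torus action gives a map from the trivial bundle $\mathrm{Lie}(T) \otimes \bC$ to $K$. It is an isomorphism away from finitely many interior points. The operator on the trivial bundle is onto, hence so is that on $K$.

To first order, moving a contact point of order $r$ leaves the Taylor coefficients of order $<r-1$ unchanged. Regularity of the contact stratum therefore implies that the linearized operator for $u$ (including deformations of the domain) remains onto if we ask the normal components to vanish to order $r-1$. Since $r-1 \geq \min(r_1,r_2)$, the operator on $I$ is onto.
\end{proof}

Each Hamiltonian chord in $Y$ lifts to a nondegenerate family of chords, which is a copy of $T$. We therefore use the standard Morse-Bott model for the Fukaya category (see \cite[Section 7]{seidel-genus2} and \cite[Section 4]{sheridan11}, as well as \cite{biran-cornea} for monotone pearl complexes). Its morphism spaces are sums of Morse complexes of those tori, for perfect Morse functions. Its operations count trees of polygons, joined by generically perturbed gradient lines.

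Lemma \ref{th:regular} says that we can use the lifted data in this model. Removing a bubble lowers the index by at least two. So the only bubbling in codimension one is that of a Maslov index two disc at a stationary strip. As usual, it cancels between the two sides, because the potentials agree.

\begin{lemma} \label{th:functor}
The generators of Morse degree zero span an $A_\infty$-subcategory. It is the Fukaya category of $A,B \subset Y$, twisted by \eqref{eq:weights}.
\end{lemma}

\begin{proof}
An input of Morse degree zero imposes only an open dense condition. Consider trees with such inputs, with $r$ finite edges, and with an output of Morse degree $j$. By \eqref{eq:excess}, they form a space of dimension $j + r + \sum \iota(\tilde u)$, where the sum is over the vertices. All terms are nonnegative. So an isolated tree has $j = 0$, and consists of a single polygon $\tilde u$, which avoids $\Delta$ and projects to an isolated polygon $u$. The condition at the output picks one element from each $T$-orbit of such lifts.

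An isolated $u$ is transverse to $D_1$. At each intersection point, a lift passes through exactly one of the two components of $\pi^{-1}(D_1)$, given by $f_3$ and $f_4$. Fix these choices. Then a lift avoiding $\Delta$ is a holomorphic section of a principal $(\bC^*)^\nu$-bundle over the disc, with prescribed absolute values on the boundary. By solving the Dirichlet problem, one sees that these sections form exactly one $T$-orbit. The bundle $K$ is trivialized by the torus action, so the orbit counts with the same sign as $u$.

The boundary class of $\tilde u$ in $H_1(T)$ is the sum, over its intersections with toric divisors, of the fibre components of their ray generators. That component is $e$ for $f_4$, and zero for $f_1,f_2,f_3$. Summing the holonomies over all choices, we find that $u$ has total weight
\[
(1+\kappa_1)^{u \cdot D_1}\, \kappa_2^{u \cdot D_2}\, \kappa_3^{u \cdot D_3}. \qedhere
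\]
\end{proof}

Write $\Phi$ for the resulting $A_\infty$-functor, from the twisted category of $A,B$ to $\scrF(X;\bC)_\lambda$.

\subsection{Splitting off a Clifford algebra}
Filter $\HF(\tilde A,\tilde A)$ by degree. The associated spectral sequence is multiplicative, and starts with $H^*(A \times T)$ \cite{buhovsky}. The classes in $H^1(T)$ survive, because $\rho$ is critical. The point class of $A$ survives, because it is represented by $z = \Phi^1(\eps_A)$. Hence, the associated graded algebra is $H^*(A \times T)$.

The classes in $H^1(T)$ satisfy the Clifford relations for the Hessian of $W_F$ \cite{biran-cornea}. Since that is nondegenerate and $\nu$ is even, they generate a subalgebra $M \cong \mathit{End}(S)$ of dimension $2^\nu$, for a $\bZ/2$-graded vector space $S$. This subalgebra contains everything of filtration degree $\leq 4$, but it does not contain $z$. In the split-closure, we can write
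\[
\tilde A \cong S \otimes A', \qquad \tilde B \cong S \otimes B',
\]
where $A'$ and $B'$ have two-dimensional endomorphism algebras.

The graded commutator of $z$ with a class in $H^1(T)$ is even, and has filtration degree $<6$. So it lies in $M$. Thus $[z,\cdot]$ is a derivation of $M$, and it is necessarily inner. It follows that
\begin{equation} \label{eq:z}
z = m \otimes 1 + 1 \otimes \eps',
\end{equation}
where $m \in M$ is odd, and $\eps'$ is a nonzero odd endomorphism of $A'$.

Each of $\HF(\tilde A,\tilde B)$ and $\HF(\tilde B,\tilde A)$ has dimension $\leq 2^\nu$, since the two Lagrangians meet cleanly along one torus. Both are nonzero, because $z = \Phi^1(\beta)\Phi^1(\alpha)$. So the morphism spaces between $A'$ and $B'$ are one-dimensional, with generators $\alpha'$ and $\beta'$, and
\[
\Phi^1(\alpha) = m_\alpha \otimes \alpha', \qquad \Phi^1(\beta) = m_\beta \otimes \beta'.
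\]
Therefore, $z = \pm m_\beta m_\alpha \otimes \beta'\alpha'$, where $\beta'\alpha'$ is homogeneous. Comparison with \eqref{eq:z} shows that $\beta'\alpha'$ is odd, that $m = 0$, and that $m_\beta m_\alpha$ is a nonzero scalar.

Use $m_\alpha$ to identify the two copies of $S$, shifting $B'$ if $m_\alpha$ is odd, and rescale $\beta'$. After that, $m_\alpha = m_\beta = 1$. We also have $\alpha'\beta' \neq 0$, since $\Phi^1(\eps_B) \neq 0$. So $(A',B')$ is an $A_2$-pair, and on minimal models $\Phi$ is a functor as in Lemma \ref{th:rigid}. That Lemma completes the proof of Proposition \ref{th:transfer}.

\subsection{Proof of Theorem \ref{th:belyi}}
Suppose that (i) holds. We first claim that every elliptic curve over $\bar\bQ$ is the fibre of $G_5$ at a point of the form \eqref{eq:weights}. Choose a point of order three, and write the curve as $y^2 + a_1xy + a_3y = x^3$. After rescaling, $a_1$ and $a_3 \neq 0$ are algebraic integers. Define $w$ and $v$ by
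\[
w + w^{-1} = a_3, \qquad v + v^{-1} = a_1 - a_3.
\]
They are algebraic units. Set $(\kappa_1,\kappa_2,\kappa_3) = (w^2, wv, wv^{-1})$. Then \eqref{eq:weights} satisfies $a+b+c = wa_1$ and $abc = w^3a_3$, which proves the claim.

Apply the claim to $E$. Apply it also to a curve whose quotient by a point of order three is $E$. This gives two triples of units, such that $E$ is the fibre of $G_5$ at the first, and the fibre of $G_5'$ at the second. Choose $(Y,A,B)$ to suit both of the resulting toric varieties $V'$. By Proposition \ref{th:fivefold}, $E$ is the fibre of $\scrE$ at one of the two triples. Let $X$ be the corresponding Fano hypersurface. By Propositions \ref{th:transfer} and \ref{th:leading}, $D^\pi\scrF(X;\bC)_\lambda$ contains $\scrD(E)$ as a full subcategory. Being smooth, it is a direct summand. This proves (iii), which obviously implies (ii).

Finally, suppose that (ii) holds. By Lemma \ref{th:torelli}, two summands of the form $\scrD(E')$ in the Fukaya categories of $X$ are either equal or orthogonal. Each has four-dimensional Hochschild homology, and $\OC$ is injective on any finite orthogonal sum of them. So there are at most $\frac14 \dim H^*(X;\bC)$ such summands. By the same Lemma, only finitely many curves $E'$ occur.

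A field automorphism $\sigma$ of $\bC$ acts on coefficients and on local systems. Since the underlying counts are integers, it induces a $\sigma$-linear equivalence $\scrF(X;\bC)_\lambda \to \scrF(X;\bC)_{\sigma(\lambda)}$. Hence, every conjugate of $E$ occurs. So $j(E)$ has only finitely many conjugates, which means that it is algebraic. This proves (i). \qed

\end{document}
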